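\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{construction}[theo]{Construction}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\O{\mathcal O}\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\bD{\mathbf D}
\def\Dir{\operatorname{Dir}}\def\Cl{\operatorname{Cl}}
\def\Hom{\operatorname{Hom}}\def\Perf{\operatorname{Perf}}
\def\Hol{\operatorname{Hol}}\def\Conn{\operatorname{Conn}}
\def\gr{\operatorname{gr}}

\title[Riemann--Hilbert for log Calabi--Yau surfaces]
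{A Riemann--Hilbert correspondence for log Calabi--Yau surfaces:\\
Holonomic modules and vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be the complement of an anticanonical cycle in a rational surface, and
let $\Omega$ be its holomorphic symplectic form. For $0<|q|<1$ we show that the
derived category of holonomic modules on the quantization $U_q$ is equivalent to
the Fukaya category of $U$ with complexified symplectic form
$\pm\Omega/(2\pi i\log q)$, defined through the vanishing cycles of a genus one
Lefschetz fibration. This proves the Riemann--Hilbert conjecture of Kontsevich and
Soibelman, in that model, for all Looijenga pairs and all positions of the blown
up points. For surfaces with a smooth anticanonical curve we show that the
category of compactly supported objects has a $GL_3(\Z)$ duality, which mixes the
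periods of the curve with the noncommutativity parameter. Both results apply to
the Landau--Ginzburg mirrors of Del Pezzo surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic symplectic manifold $(U,\Omega)$ and a complex number $\hbar\neq0$
give rise to two categories of branes. One consists of the holonomic modules over
a quantization of $U$. The other is a Fukaya category, for which the real and
imaginary parts of $\Omega/\hbar$ supply the symplectic form and the B-field.
Kontsevich and Soibelman \cite{KS} have proposed that these are two descriptions
of the same thing.

\begin{conj}\label{conj}
The derived category of holonomic modules over the quantization of $U$ is
equivalent to the Fukaya category of $(U,\Omega/\hbar)$, with matching conditions
at infinity.
\end{conj}

For a cotangent bundle this is a form of the classical Riemann--Hilbert
correspondence. For $U=(\C^*)^2$ and $q=e^\hbar$, holonomic modules are
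$q$-difference equations. The conjecture is then the description of these equations
by bundles with two filtrations on $E=\C^*/q^\Z$. That description was formulated by
Kontsevich and Soibelman and rests on \cite{Sa,PR,RSZ}; see \cite{Mo1} and
\cite[Theorem 1.10]{BBG}.

For other log Calabi--Yau surfaces, the closest results concern moduli spaces.
Joshi and Roffelsen \cite{JR} showed that the monodromy manifold of
$q$-Painlev\'e VI is the complement of an elliptic curve in a quartic Del Pezzo
surface. Bousseau, Bridgeland and Giovenzana \cite{BBG} obtained such complements
in every degree, for generic parameters, as two-dimensional moduli spaces of
doubly filtered bundles.

Here we prove the categorical statement for all Looijenga pairs $(Y,D)$, that is,
rational surfaces with an anticanonical cycle of rational curves. The link between
the two sides is a Landau--Ginzburg model of the kind that Auroux, Katzarkov and
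Orlov \cite{AKO} found to be mirror to Del Pezzo surfaces: a Lefschetz fibration
with closed genus one fibers, a non-exact symplectic form and a B-field.

\begin{construction}\label{constr}
After blowing up nodes of $D$, which does not change $U=Y\setminus D$, the surface
$Y$ is a blowup of a toric surface at $n$ smooth points of the boundary
\cite[Proposition 1.3]{GHK}. Let $v_1,\dots,v_n$ be the corresponding rays of the
fan. Let $R$ be a set of rays which contains all the $v_i$ and omits some pair of
opposite rays of the fan. Any finite set of directions containing the $v_i$
qualifies once the fan is refined. For $0<|q|<1$ these data determine:

$(i)$ a noncommutative surface $U_q$, the category $\Hol_R(U_q)$ of holonomic
complexes which go to infinity in the directions $R$, and its subcategory
$\bD_c(U_q)$ of compactly supported complexes (\S\ref{s:nc});

$(ii)$ a genus one Lefschetz fibration $W:U\to\R^2$ with $n$ critical points,
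compatible with $\kappa=B+i\omega=\pm\Omega/(2\pi i\log q)$ (\S\ref{s:lg});

$(iii)$ the Fukaya category $\cF_R(W,\kappa)$ of branes with ends in the directions
$R$, and its subcategory $\cF_c(W,\kappa)$ of compact branes (\S\ref{s:vc}).
\end{construction}

\begin{theo}\label{th:1}
For every Looijenga pair and every $q$ with $0<|q|<1$ there is an equivalence
$$\Hol_R(U_q)\cong\cF_R(W,\kappa),$$
which restricts to an equivalence $\bD_c(U_q)\cong\cF_c(W,\kappa)$.
\end{theo}

No positivity is assumed of $D$. The blown up points may be infinitely close or
lie in the same $q$-orbit, and the equivalence is one of DG categories. The
coordinates of the points on $U_q$ are those on $U$ up to universal factors
$\pm1$, $\pm q^{1/2}$ (Proposition \ref{prop:map}).

Let $W_k:M_k\to\C$ be the fibration which is mirror in \cite{AKO} to the blowup of
$\PP^2$ at $k$ points. For a class $\kappa\in H^2(M_k,\C)$, write $\tau$ for its
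value on the fiber; we always assume $\operatorname{Im}\tau>0$.

\begin{theo}\label{th:2}
For $k\le 8$ and any $\kappa$ there is a Looijenga pair such that
$\cF_c(W_k,\kappa)\cong\bD_c(U_q)$ with $q=e^{2\pi i\tau}$. If $X$ is a Del Pezzo
surface and $E\cong\C^*/q^\Z$ is a smooth anticanonical curve in $X$, then the
category of complexes on $X\setminus E$ with finite length cohomology is also of
the form $\bD_c(U_q)$.
\end{theo}

Thus the appearance of affine Del Pezzo surfaces as monodromy spaces is an
instance of homological mirror symmetry, and it extends from points to all objects
and morphisms.

The surfaces of \cite{AKO} are in general noncommutative, with a parameter
$\sigma$ on the curve $E$. When the boundary is smooth, the correspondence becomes
a symmetry within this class of surfaces. We say that $(E,\sigma)$ has
\emph{periods} $(\omega_1,\omega_2,\omega_3)$ if
$E\cong\C/(\Z\omega_1+\Z\omega_2)$ and $\sigma=\pm\omega_3$. The fibration $W_k$
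makes sense for every $k$: one adds further parallel copies of its last vanishing
cycle.

\begin{theo}\label{th:3}
Let $X$ be a noncommutative rational ruled surface blown up at $m\geq1$ points of a
smooth anticanonical curve $E$, with periods $(\omega_1,\omega_2,\omega_3)$. Let
$(\omega_1',\omega_2',\omega_3')$ be a triple in the same $GL_3(\Z)$-orbit, with
$\omega_1',\omega_2'$ independent over $\R$. Then there is a surface $X'$ of the
same kind, with the same $m$ and with periods $(\omega_i')$, such that
$$\bD_c(X\setminus E)\cong\bD_c(X'\setminus E').$$
The family of categories $\cF_c(W_k,\kappa)$, for each $k\ge2$, has the same
duality.
\end{theo}

The periodicity in $\kappa$ noted in \cite[\S4.5]{AKO} keeps $\tau$ fixed. Theorem
\ref{th:3} can exchange $\tau$ and $\sigma$.

\begin{remark}
The scope of these results is limited in two ways. We treat Conjecture \ref{conj}
only in complex dimension two. Also, as in \cite{AKO}, Fukaya categories are
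defined by Floer theory in the fiber of a Lefschetz fibration; we do not compare
them with a category built from all Lagrangians in the total space.

The analytic input to Theorem \ref{th:1} is the known case of the torus, recalled
as Theorem \ref{th:rh}. The proof of Theorem \ref{th:3} is a derived and orbifold
version of the description of difference modules by bundles on a $3$-manifold, due
to Charbonneau and Hurtubise \cite{CH} and Mochizuki \cite{Mo2}. That monodromy
exchanges the step of an elliptic difference equation with a period goes back to
Krichever \cite{Kr} and Rains \cite{Ra}.
\end{remark}

In \S\ref{s:nc} we define the noncommutative surfaces and describe their
one-dimensional sheaves by $q$-connections and lattices. In \S\ref{s:lg} we
construct $W$. In \S\ref{s:vc} we define the Fukaya categories and compute the
mirror map. The three theorems are proved in \S\ref{s:proof}.

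\section{Derived categories of noncommutative surfaces}\label{s:nc}

All triangulated categories are pretriangulated DG categories over $\C$. Fiber
products are homotopy fiber products, and $\Hom$ denotes the complex of morphisms.

\subsection{Directed sums}

Let $\rho_i:\cA_i\to\cC$ be functors indexed by a totally ordered set.

\begin{defi}
The \emph{directed sum} $\Dir(\cA_i)$ over $\cC$ is the pretriangulated category
generated by the $\cA_i$, where for $A\in\cA_i$, $A'\in\cA_j$ and $i<j$ we put
$$\Hom(A,A')=\Hom_\cC(\rho_iA,\rho_jA'),\qquad \Hom(A',A)=0.$$
It has component functors $\gr_i$ to $\cA_i$ and a total functor $\rho$ to $\cC$.
The kernel of $\rho$ is the category $\Cl(\cA_i)$ of \emph{closed objects}.
\end{defi}

An object $S\in\cC$ in place of $\cA_i$ stands for the functor $\bD^b(\C)\to\cC$,
$V\mapsto V\otimes S$. We use three formal properties.

(a) A consecutive group of terms may be replaced by its directed sum.

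(b) $\Dir(\cC,\dots,\cC)$ is the category of filtered objects, the later terms being
subobjects. Given functors $\cA_i'\to\cA_i$, we have
$\Dir(\cA_i')=\Dir(\cA_i)\times_{\bigoplus\cA_i}\bigoplus\cA_i'$, and likewise for
$\Cl$.

(c) An object of $\Dir(\cC,\cB)$ is a triangle $\rho B\to T\to A$, with total object
$T$ and components $A$, $B$. Rotation of triangles gives an equivalence
$\Dir(\cC,\cB)\cong\Dir(\cB,\cC)$ which exchanges the total functor and the
$\cC$-component.

\begin{lemma}\label{l:mut}
Let $p$ be a point of an elliptic curve $E$, and let $\cC$ be $\bD^b(E)$ or its
subcategory of objects supported at $p$. There is an equivalence
$\Dir(\cC,\O_p)\cong\Dir(\O_p,\cC)$ which commutes with $\rho$ and changes the
$\cC$-component by $\otimes\,\O_E(-p)$.
\end{lemma}

\proof
The generator $O$ of the second term is exceptional. Mutating $\cC$ through $O$
replaces $A$ by the fiber $A'$ of $A\to\Hom(A,O)^*\otimes O$. The object $\rho A'$ is
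the inverse spherical twist of $A$, namely $A(-p)$. We have
$\Hom(O,A')=\Hom(A,\O_p)^*[-1]$. This maps isomorphically to
$\Hom_\cC(\O_p,\rho A')$, because by Serre duality $\Hom_\cC(\O_p,A)$ cancels the
summand $\Hom(A,\O_p)^*\otimes\operatorname{Ext}^1(\O_p,\O_p)[-1]$. So the mutated
decomposition is $\Dir(\O_p,\cC)$. In both decompositions the $\cC$-component is the
quotient by $O$.
\endproof

The same calculation gives the usual mutation rule \cite{Se}. In a directed sum of
stable sheaves on $E$, mutating two neighbours amounts to applying the spherical
twist in one to the other, compatibly with $\rho$.

\subsection{Quantum toric surfaces and their blowups}

Let $A$ be the quantum torus, with basis $X^m$, $m\in\Z^2$, and product
$X^mX^{m'}=q^{\det(m,m')/2}X^{m+m'}$. Put $x=X^{(1,0)}$ and $y=X^{(0,1)}$. Fix a
smooth complete fan. We choose coordinates so that the two opposite rays omitted
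from $R$ are the vertical rays $(0,\pm1)$.

For a cone $\sigma$, let $A_\sigma\subset A$ be spanned by the $X^m$ with
$m\in\sigma^\vee$. These algebras are noetherian of finite global dimension, and
they define the quantum toric surface $Z_q$:
$$\bD^b(Z_q)=\lim_\sigma\Perf(A_\sigma).$$
For a ray with primitive generator $v$ we have
$A_v=\C\langle x_v^{\pm1},y_v\rangle$, where $x_v,y_v$ are monomials with
$x_vy_v=qy_vx_v$. Write $\widehat A_v$ for the $y_v$-adic completion.

Let $z_\sigma\in A_\sigma$ be the product of the boundary coordinates. The quotients
$A_\sigma/(z_\sigma)$ are commutative and glue to the toric boundary $D$. This gives
a restriction functor $\rho:\bD^b(Z_q)\to\Perf(D)$.

Let $p_i\in D$ be the point $x_{v_i}=a_i$ of the component $D_{v_i}$, where
$a_i\in\C^*$. The blowup $Y_q$ is defined by
\begin{equation}\label{eq:blowup}
\bD^b(Y_q)=\Dir\bigl(\bD^b(Z_q),\O_{p_1},\dots,\O_{p_n}\bigr)\quad\text{over }\Perf(D).
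\end{equation}
This is the blowup formula of Orlov and Van den Bergh \cite{VdB}. It includes
infinitely close points (compare \cite[\S2.2]{AKO}), and its total functor $\rho$ is
restriction to $D$.

The functor $\rho$ has a right adjoint $i_*$. Indeed, if $\rho_\cA$ and $\rho_\cB$ have
right adjoints $r_\cA$ and $r_\cB$, then the right adjoint on $\Dir(\cA,\cB)$ sends $G$
to the object with components $B=r_\cB G$ and
$r_\cA\operatorname{Cone}(\rho_\cB B\to G)$.

Let $\cT_{v,a}\subset\Perf(D)$ consist of the objects supported at the point $x_v=a$
of $D_v$, and put $\cT=\bigoplus_{v\in R,\,a\in\C^*}\cT_{v,a}$. Let $\bD_R(Z_q)$ and
$\bD_R(Y_q)$ be the preimages of $\cT$ under $\rho$. They quantize complexes supported
on curves which meet $D$ at finitely many smooth points of the components indexed by
$R$. The formula for $i_*$ shows that $i_*\cT\subset\bD_R(Y_q)$.

\begin{defi}
$\bD^b(U_q)$ is the quotient of $\bD^b(Y_q)$ by the thick subcategory generated by
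$i_*\Perf(D)$. The full subcategories $\Hol_R(U_q)$ and $\bD_c(U_q)$ are the essential
images of $\bD_R(Y_q)$ and of $\ker\rho$.
\end{defi}

By adjunction, $\ker\rho\to\bD_c(U_q)$ is an equivalence.

\begin{lemma}\label{l:quot}
$\Hol_R(U_q)=\bD_R(Y_q)/\cN$, where $\cN$ is the thick subcategory generated by
$i_*\cT$.
\end{lemma}

\proof
By Verdier's criterion it suffices to factor through $\cN$ every map $M\to K$, where
$M\in\bD_R(Y_q)$ and $K$ is in the thick closure of $i_*\Perf(D)$. For $K=i_*G$ the
map factors through $i_*\rho M$. The property passes to summands.

Suppose it holds for $K'$ and $K''$ in a triangle $K'\to K\to K''$. Factor $M\to K''$
through $N''\in\cN$, and let $M'$ be the fiber of $M\to N''$. Then $M'\to K$ lifts to
$K'$, and so factors through some $N'\in\cN$. The map $M\to K$ therefore factors
through the pushout of $M\leftarrow M'\to N'$, which is an extension of $N''$ by $N'$.
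\endproof

\subsection{Connections and lattices}

A \emph{$q$-connection} is an $A$-module which is free of finite rank over
$\C[x^{\pm1}]$. Let $v$ be a primitive vector in the open right half-plane. A
$q$-difference module over $\C((x))$ is \emph{pure of type $v$} if it has a
$\C[[x]]$-lattice on which $x_v$ acts bijectively. Such a lattice can be enlarged to an
$A_v$-stable one, which is then an $\widehat A_v$-module. For $v$ in the left
half-plane we use $\C((x^{-1}))$ instead. Let $\cP_v$ be the category of pure modules
of type $v$.

We need the following known results \cite{Sa,PR,RSZ,Mo1}. For part (3) in this form,
see \cite[Theorem 1.10]{BBG}.

\begin{theo}\label{th:rh}
Let $E=\C^*/q^\Z$.

$(1)$ Every formal $q$-difference module is canonically a direct sum of pure modules.
So a $q$-connection $H$ has pure parts $H_v\in\cP_v$ at $x=0$ and $x=\infty$.

$(2)$ There is an equivalence $\Phi_v$ from $\cP_v$ to the category of semistable bundles
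on $E$ of a slope determined by $v$. In each half-plane, every rational slope occurs
once.

$(3)$ The bundle $\cV(H)$ on $E$ to which $H^{an}$ descends has two filtrations with
semistable factors of ascending slopes. The factors are the $\Phi_v(H_v)$, for $v$ in the
right and in the left half-plane respectively. This is an equivalence from
$q$-connections to bundles with two such filtrations, where morphisms preserve the
filtrations indexed by slope.
\end{theo}

Let $\Conn_R$ be the abelian category of $q$-connections with $H_v=0$ for $v\notin R$,
and put $\cS_v=\bD^b(\cP_v)$. Morphisms between $q$-connections, or between pure
modules, are computed by two-term complexes, and both classes are closed under
extensions. Hence $\bD^b(\Conn_R)$ and $\cS_v$ are full subcategories of $\Perf(A)$ and
$\Perf(\widehat A_v[y_v^{-1}])$.

Let $\cK_v\subset\Perf(\widehat A_v)$ consist of the complexes $K$ whose derived
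quotient $K/y_v$ has finite dimensional cohomology. Equivalently, the cohomology of $K$
is finitely generated over $\C[[y_v]]$. Inverting $y_v$ is a Verdier localization
$\cK_v\to\cS_v$, whose kernel is generated by the one-dimensional modules $\C_{v,a}$.

\begin{lemma}\label{l:lattice}
Let $H\in\Conn_R$, and let $K_v\subset H_v$ be $A_v$-stable lattices. There is a coherent
sheaf $M\in\bD_R(Z_q)$ which restricts to $H$ on the torus and has completion $K_v$ along
each $D_v$.
\end{lemma}

\proof
Every cone lies in one of the two closed half-planes. Let $\sigma$ lie in the right one;
the other case is symmetric. The module $H$ is dense in
$H\otimes\C((x))=\bigoplus_wH_w$. Put
$$M_\sigma=H\cap\Bigl(\bigoplus_{w\in\sigma}K_w\oplus\bigoplus_{w\notin\sigma}H_w\Bigr).$$
We have $X^mK_w=y_w^{\langle m,w\rangle}K_w$. So $M_\sigma$ is an $A_\sigma$-module, and
these modules are compatible with localization to faces.

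The $\C[x]$-module $H_0=H\cap\bigoplus K_w$ is finitely generated, and it is open in
$M_\sigma$. For each $w\notin\sigma$ some $m\in\sigma^\vee$ has $\langle m,w\rangle<0$.
Hence $A_\sigma H_0$ is dense in $M_\sigma$, and therefore equal to it. So $M$ is
coherent. Finally, density gives
$M_\sigma/z_\sigma^jM_\sigma=\bigoplus_{w\in\sigma}K_w/z_\sigma^jK_w$ for all $j$, which
proves the remaining claims.
\endproof

\begin{prop}\label{p:glue}
Restriction and completion give an equivalence
$$\bD_R(Z_q)\cong\bD^b(\Conn_R)\times_{\bigoplus_{v\in R}\cS_v}\bigoplus_{v\in R}\cK_v,$$
under which $\rho$ becomes $\bigoplus K_v/y_v$.
\end{prop}

\proof
We first check that the functor is defined. The cohomology sheaves of an object of
$\bD_R(Z_q)$ lie in $\bD_R(Z_q)$, so let $M$ be such a sheaf, with restriction $H$ to the
torus.

The vertical rays are not in $R$. So $y$ is bijective on the two corresponding charts, and
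$H$ is finitely generated over both $\C[x^{\pm1}][y]$ and $\C[x^{\pm1}][y^{-1}]$. Choose a
finite $\C[x^{\pm1}]$-submodule $H'$ which generates $H$ over both rings. For large $j$ the
submodule $\sum_{i=0}^jy^{-i}H'$ is stable under $y$, hence equals $H$. The torsion of $H$
has finite $q$-invariant support, so it vanishes. Thus $H$ is a $q$-connection.

Let $w\notin R$, let $\sigma$ be the smallest cone containing $w$, and let
$J\subset A_\sigma$ be the ideal of the closed orbit. The support condition gives
$JM_\sigma=M_\sigma$. The image of $M_\sigma$ in $H_w$ is bounded, and the monomials in
$J^j$ have $w$-order at least $j$. So the image is zero. Since it spans $H_w$, we get
$H\in\Conn_R$. By Lemma \ref{l:lattice}, $\widehat A_v[y_v^{-1}]\otimes_AH=H_v$ for every
such $H$.

Next we prove full faithfulness. Let $j$ and $j_v$ be the inclusions of the torus and of
the chart of $v$, and let $M'\in\bD_R(Z_q)$. The cohomology of the fiber of
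$M'\to j_*j^*M'$ is a union of finite dimensional modules supported at smooth points of the
$D_v$, $v\in R$. By Fitting decomposition this fiber is $\bigoplus_vj_{v*}\Gamma_v$, where
$\Gamma_v$ is the fiber of $M_v'\to M_v'[y_v^{-1}]$. Completion does not change $\Gamma_v$,
and
$$\Hom(M,j_{v*}\Gamma_v)=\Hom_{\widehat A_v}(\widehat M_v,\Gamma_v).$$
So on both sides of the asserted equivalence, the map from the complex of morphisms to
$\Hom_A(j^*M,j^*M')$ has the same fiber.

Finally, the fiber product is generated by the objects $(0,\C_{v,a})$ and by
$q$-connections with lattices. The former come from points of $D$, and the latter from Lemma
\ref{l:lattice}.
\endproof

Induction from $\C[x_v^{\pm1}]$ to $\widehat A_v[y_v^{-1}]$ defines functors
$\iota_a:\cT_{v,a}\to\cS_v$. Order $\C^*$ by increasing modulus, breaking ties
arbitrarily.

\begin{lemma}\label{l:local}
Each $\iota_a$ is fully faithful. The images of $\iota_a$ and $\iota_b$ coincide if
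$a/b\in q^\Z$ and are orthogonal otherwise. There is an equivalence
$\cK_v\cong\Dir\bigl((\cT_{v,a})_{a\in\C^*}\bigr)$ over $\cS_v$, under which
$\bigoplus_a\gr_aK=K/y_v$.
\end{lemma}

\proof
We drop the index $v$. Put $P_a=\widehat A/\widehat A(x-a)=\C[[y]]e$, so that $x$ acts on
$y^je$ by $q^ja$. Then $\iota_a\O_a=P_a[y^{-1}]$. Morphisms out of this module are computed
by the operator $x-a$, which gives the first two assertions.

The $P_a$ generate $\cK$. Indeed, a torsion-free module is filtered by modules $P_a$, as one
sees by saturating an eigenvector of $x$, and $\C_a$ is the cone of $P_{qa}\to P_a$.

For $K\in\cK$, let $K_a$ be its local cohomology at $a$ as a complex of
$\C[x^{\pm1}]$-modules. For a module this is the generalized eigenspace. The maps
$f\otimes k\mapsto fy^{-1}\otimes yk$ give, for each $q$-orbit, a sequence
$$\cdots\to\iota_{a/q}K_{a/q}\to\iota_aK_a\to\iota_{qa}K_{qa}\to\cdots$$
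over $K[y^{-1}]$. Its successive cones are the $\iota_a\bigl((K/y)_a\bigr)$. For $K=P_b$ we
obtain $P_b[y^{-1}]$, filtered with a single step at $b$. So we have defined a functor to the
directed sum, which sends generators to generators.

The complex of morphisms from the image of $P_b$ to the image of $K$ is
$\Hom(\iota_b\O_b,\iota_bK_b)$. This is the fiber of $x-b$ on $K_b$, which equals
$\Hom(P_b,K)$. So the functor is an equivalence.
\endproof

\subsection{Surfaces with a smooth anticanonical curve}\label{ss:ruled}

Let $\pi_1,\pi_2:E\to\PP^1$ be the quotients by $z\mapsto-z$ and $z\mapsto\sigma-z$. Let $N$ be
a line bundle on $E$, and let $p_1,\dots,p_m\in E$. The surfaces in Theorem \ref{th:3} are
defined by
$$\bD^b(X)=\Dir\bigl(\bD^b(\PP^1),\O_{p_m},\dots,\O_{p_1},\bD^b(\PP^1)\bigr)
\quad\text{over }\bD^b(E),$$
where the first term maps by $N\otimes\pi_2^*$ and the last by $\pi_1^*$. By Lemma \ref{l:mut}
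the points can be moved to the end at the cost of changing $N$. So this is the blowup, in the
sense of (\ref{eq:blowup}), of a noncommutative ruled surface \cite{Ra}. We put
$\bD_c(X\setminus E)=\ker\rho$. Its objects are chains
\begin{equation}\label{eq:chain}
\pi_1^*A_1=G_0\to G_1\to\cdots\to G_m=N\otimes\pi_2^*A_2
\end{equation}
with an identification of the $i$-th cone with $V_i\otimes\O_{p_i}$, where
$V_i\in\bD^b(\C)$.

We also allow \emph{zigzags}, in which some of the arrows are reversed. Lemma \ref{l:mut}
turns an arrow $G\to G'$ into an arrow $G'\to G(p_i)$. So reversing the $i$-th arrow gives an
equivalent category, provided $N$ is twisted by $\O(\pm p_i)$. We may also twist $N$ by
$\pi_2^*\O(1)$. Hence every category of zigzags has the form $\bD_c(X\setminus E)$.
Conversely, for $m\ge1$ every $\bD_c(X\setminus E)$ is a category of zigzags with
$\deg N=0$.

\section{The Landau--Ginzburg models}\label{s:lg}

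We return to the commutative pair $(Y,D)$, blown up at the points $x_{v_i}=a_i$, with
$\Omega=d\log x\wedge d\log y$. Write $q=e^\hbar$, $\hbar=2\pi i\tau$, and
$$\kappa=B+i\omega=\pm\frac{\Omega}{2\pi i\hbar}.$$
The sign will be fixed in \S\ref{ss:map}.

\begin{lemma}\label{l:fib}
The map $(-\log|x|,-\log|y|)$ can be modified near the exceptional curves to a proper genus
one Lefschetz fibration $W:U\to\R^2$. It has $n$ critical points, and the $i$-th critical value
lies far out in the direction $v_i$. Its fibers are symplectic for $\omega$, and the integral
of $\kappa$ over a fiber is $-1/\tau$.
\end{lemma}

\proof
We use the circle-invariant model of \cite[\S5]{Au}. For each blown up point $(v,a)$, consider
the preimage in $U$ of $\{|x_v-a|<\delta,\ |y_v|<\delta\}$. For small $\delta$ these sets are
disjoint. The circle action which rotates $y_v$ and fixes $x_v$ lifts to this set. Its fixed
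points are the nodes of the curve $x_v=a$, one for each blowup. Near a node there are
coordinates $u,w$ of weights $1,-1$ such that $uw=\log(x_v/a)$ and $\Omega=\pm du\wedge dw$.

Choose a circle-invariant function $g$ with the following properties:
\begin{itemize}
\item $g=-\log|y_v|$ near the frontier of the set, and $g\to+\infty$ at $D$;
\item away from the nodes, $g$ has negative derivative along the flow which dilates $y_v$;
\item $g=|w|^2-|u|^2+\mathrm{const}$ near each node.
\end{itemize}
One constructs $g$ on the chain $x_v=a$, extends it to nearby values of $x_v$, and
interpolates with $-\log|y_v|$ by a cutoff depending only on $x_v$. On this set, replace the
coordinate $-\log|y_v|$ of the map by $g$.

The new fibers are circle-invariant and lie in $\{|x_v|=\mathrm{const}\}$. So on the smooth
part of each fiber, $\Omega$ is a nowhere vanishing real form, of total integral $\pm4\pi^2$.
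Since $\tau$ is not real, the fibers are symplectic, and their complexified area is $-1/\tau$.

Near a node, $W=(-\operatorname{Re}uw,\,|w|^2-|u|^2)$ up to a constant. After a linear change
of the target, this is a nondegenerate holomorphic quadratic form for the flat complex
structure whose K\"ahler form is $\pm\operatorname{Re}\Omega$. For the appropriate sign,
$\omega$ tames that complex structure.
\endproof

Take the unit torus $\Sigma_0=W^{-1}(0)$ as reference fiber, and let
$\ell_v=\Sigma_0\cap\{x_v=1\}$. Join the origin to the critical values by nearly radial arcs.
As in \cite[\S4.1]{AKO}, each thimble carries a connection with curvature $-2\pi iB$, so each
vanishing cycle $L_i$ carries a flat connection.

Let $L\subset\Sigma_0$ be a curve homologous to $\ell_v$, with a flat unitary connection. Its
\emph{position} is the integral of $\kappa$ over a cylinder from $\ell_v$ to $L$, corrected by
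the logarithm of the holonomy. It lies in $\C/(\Z+\Z\tau^{-1})$, which we identify with $E$ by
$z\mapsto e^{\hbar z}$. It determines $L$ up to Hamiltonian isotopy.

\begin{lemma}\label{l:pos}
The cycle $L_i$ is homologous to $\ell_{v_i}$, and its position is $a_i^{\pm1}$, with a sign
independent of $i$.
\end{lemma}

\proof
Put $v=v_i$. The vanishing cycle is an orbit of the circle action, which gives its class. By
Stokes' theorem, its position is the integral of $\kappa$ over the disk formed by the cylinder
and the thimble.

Modulo the fiber class and exceptional $(-2)$-curves, this disk is homologous to the union of
two pieces. One is a holomorphic disk in $\{x_v=a_i\}$. The other is the cylinder swept out by
the circle $|y_v|=1$ as $x_v$ moves from $1$ to $a_i$. The form $\Omega$ vanishes on holomorphic
curves, and its integral over that cylinder is $\pm2\pi i\log a_i$. The sign is uniform because
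$\Omega=d\log x_v\wedge d\log y_v$ for all $v$.
\endproof

\section{Categories of vanishing cycles}\label{s:vc}

\subsection{Definition}

We use mirror symmetry for the fiber \cite{PZ,Po}, which identifies the derived Fukaya category
of $\Sigma_0$ with $\bD^b(E)$. A graded geodesic with a flat line bundle corresponds to a
shifted stable sheaf. Its homology class gives the rank and degree. Its position gives the
determinant, up to a point of order at most two which depends only on the class.

If the vanishing cycles $L_1,\dots,L_n$ are pairwise distinct geodesics, then
$\Dir(L_1,\dots,L_n)$ over $\bD^b(E)$ is Seidel's derived category of vanishing cycles, in the
form used in \cite[\S4.1]{AKO}. When some of them coincide we take this formula as the
definition. The functor $\rho$ sends a twisted complex of thimbles to its boundary in
$\Sigma_0$.

To allow noncompact branes, we add for each $v\in R$ an arc from the origin to infinity in the
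direction $v$. We place it just after the arcs to the critical values in that direction. Over
this arc we allow the Lagrangians swept out by geodesics of class $v$; they model the ends of
the holomorphic curves $x_v=\mathrm{const}$. Let $\cS_v'\subset\bD^b(E)$ be the subcategory
generated by these geodesics, and let $\cB_v$ be the directed sum of the $L_i$ with $v_i=v$.

\begin{defi}
With the arcs ordered clockwise, put
$$\cF_R(W,\kappa)=\Cl\bigl((\cB_v,\cS_v')_{v\in R}\bigr),\qquad
\cF_c(W,\kappa)=\Cl(L_1,\dots,L_n).$$
\end{defi}

Thus an object is a twisted complex of fibered Lagrangians whose boundaries cancel in the
reference fiber. This is the usual description of a Fukaya category by global sections of a
perverse schober \cite{KaS}. The second formula makes sense for any genus one Lefschetz
fibration, in particular for $W_k$. By the mutation rule it does not depend on the arcs.

\subsection{The mirror map}\label{ss:map}

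Embed $\cS_v$ in $\bD^b(E)$ by $\Phi_v$ when $v$ is in the right half-plane, and by
$\Phi_v[-1]$ when $v$ is in the left half-plane. Let $F_v(a)$ be the image of $\iota_a\O_a$.

The connection $H=A/A(x_v-a)$ is pure of types $v$ and $-v$ at the two ends. So $F_v(a)$ is
$\cV(H)$ up to the shift. If $x_v=X^{(c,d)}$, then $H$ has rank $|d|$, and $y$ acts on its
determinant by a constant multiple of $(ax^{-c})^{\operatorname{sgn}d}$. The shift accounts for
the sign of $d$, and we obtain two facts:
\begin{itemize}
\item the class $(\operatorname{rk},\deg)$ of $F_v(a)$ is the image of $v$ under a fixed element
of $GL_2(\Z)$;
\item $\det F_v(a)\otimes\det F_v(1)^{-1}$ is the point $a^{\pm1}$ of $E$, with a uniform sign.
\end{itemize}
Every stable bundle is, up to shift, some $F_v(a)$.

Order $R$ by decreasing phase of $F_v(a)$. This goes once around the circle of directions. If
$w$ follows $v$ within less than a half-turn, then $\chi(F_v,F_w)=-|\det(v,w)|$.

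Changing the sign of $\kappa$ reverses the orientations of both the fiber and the base of $W$.
We choose the sign for which the order just defined is clockwise.

\begin{prop}\label{prop:map}
There are constants $\epsilon_v\in\{\pm1,\pm q^{1/2}\}$, independent of the $a_i$, such that
after an autoequivalence of $\bD^b(E)$ and a choice of gradings,
$$L_i\cong F_{v_i}(\epsilon_{v_i}a_i),\qquad \cS_v'=\cS_v.$$
\end{prop}

\proof
Orient $L_i$ by $v_i$. If $v_j$ follows $v_i$ within less than a half-turn, then
$\chi(L_i,L_j)=\eta\,|\det(v_i,v_j)|$ for a universal sign $\eta$. To find $\eta$, blow up $\PP^2$
at one point of each coordinate line. The three thimbles close up to a class of square $-2$, so
their sum has Euler pairing $2$ with itself. This gives $3+\eta+\eta-\eta=2$, hence $\eta=-1$.

The classes of the $L_i$ and of the $F_{v_i}$ therefore differ by an element of $SL_2(\Z)$. We
remove it by an autoequivalence which commutes with the inversion of $E$. The subcategories
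$\cS_v'$ and $\cS_v$ then agree.

A stable sheaf of given class is determined by its determinant. By Lemma \ref{l:pos}, after
applying the inversion of $E$ if necessary, $\det L_i$ and $\det F_{v_i}(a_i)$ depend on $a_i$ in
the same way. At $a_i=1$ both determinants are invariant under inversion. For $L_i$ this holds
because its position is trivial. For $F_v(1)$ it holds because $X^m\mapsto X^{-m}$ preserves
$A/A(x_v-1)$. So they differ by a point of order at most two, which we represent by
$\epsilon_v$.
\endproof

In Construction \ref{constr}, the quantization of $U$ is by definition obtained by blowing up
the points $x_{v_i}=\epsilon_{v_i}a_i$. Factors of this kind are the usual sign and ordering
ambiguity in the quantization of a monomial.

\section{Proof of the main theorems}\label{s:proof}

We first put Theorem \ref{th:rh} in derived form.

\begin{prop}\label{p:derived}
$\bD^b(\Conn_R)\cong\Cl\bigl((\cS_v)_{v\in R}\bigr)$ over $\bD^b(E)$, with $\gr_vH=H_v$.
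\end{prop}

\proof
Group the terms by half-planes. An object of the right side is then a complex on $E$ with two
filtrations. The factors have semistable cohomology of the prescribed slopes, and subobjects have
the smaller slopes.

The differentials in the spectral sequence of either filtration go from higher to lower slope, so
they vanish. Termwise truncation therefore defines a bounded t-structure. Its heart is the category
of doubly filtered bundles with slopes given by $R$, which is $\Conn_R$ by Theorem \ref{th:rh}.

It remains to see that there are no morphisms of degree at least $2$ between objects $\cV,\cV'$ of
the heart. Put $\mathcal H=\mathcal Hom(\cV,\cV')$, and let $P,Q\subset\mathcal H$ be the subbundles
preserving the two filtrations. The complex of morphisms is the fiber of
$$R\Gamma(P)\oplus R\Gamma(Q)\to R\Gamma(\mathcal H).$$
The bundle $\mathcal H/P$ is an extension of semistable bundles of positive degree, so its $H^1$
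vanishes. Hence $H^1(P)\to H^1(\mathcal H)$ is onto, as required.
\endproof

\proof[Proof of Theorem \ref{th:1}]
Propositions \ref{p:glue} and \ref{p:derived}, Lemma \ref{l:local} and properties (a), (b) give
\begin{equation}\label{eq:toric}
\bD_R(Z_q)\cong\Cl\bigl((\cK_v)_v\bigr)\cong\Cl\bigl((\cT_{v,a})_{v,a}\bigr)
\quad\text{over }\bD^b(E).
\end{equation}
Here the pairs $(v,a)$ are ordered lexicographically, the skyscraper sheaf in $\cT_{v,a}$ maps to
$F_v(a)$, and restriction to $D$ is the sum of the component functors.

We now blow up. Let $\cB_{v,a}$ be the directed sum of the $\O_{p_i}$ located at $(v,a)$, and put
$\cB=\bigoplus\cB_{v,a}$. By (\ref{eq:blowup}) and property (b),
$$\bD_R(Y_q)=\bD_R(Z_q)\times_\cT\Dir(\cT,\cB),$$
where the second factor maps to $\cT$ by its first component. By property (c) we may replace this
factor by $\Dir(\cB,\cT)$, mapping to $\cT$ by its total functor. Together with (\ref{eq:toric}) this
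gives
\begin{equation}\label{eq:Y}
\bD_R(Y_q)\cong\Cl\bigl((\cB_{v,a},\cT_{v,a})_{v,a}\bigr).
\end{equation}
Restriction from $Y_q$ to $D$ is the sum of the $\cT_{v,a}$-components.

For each $v$, move the finitely many objects $\O_{p_i}$ with $v_i=v$ in front of all the terms
$\cT_{v,a}$. By Lemma \ref{l:local}, such an object is either orthogonal to the image of $\cT_{v,a}$ or
is its skyscraper sheaf. In the first case the two terms commute, and in the second we apply Lemma
\ref{l:mut}. Each $\cT_{v,a}$ is mutated finitely many times. Its component functor changes only by an
autoequivalence which preserves the skyscraper sheaf.

By Proposition \ref{prop:map}, the objects now in front generate $\cB_v$. Their order does not matter,
since any two of the corresponding sheaves are isomorphic or orthogonal. The terms $\cT_{v,a}$
reassemble to $\cK_v$. Thus
\begin{equation}\label{eq:main}
\bD_R(Y_q)\cong\Cl\bigl((\cB_v,\cK_v)_v\bigr)
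=\cF_R(W,\kappa)\times_{\bigoplus\cS_v}\bigoplus\cK_v .
\end{equation}
Up to the autoequivalences just mentioned, restriction to $D$ sends $(F,(K_v))$ to
$\bigoplus K_v/y_v$.

By Nakayama's lemma this restriction vanishes exactly when all $K_v=0$. So $\ker\rho$ is identified
with $\cF_c(W,\kappa)$.

Moreover, $\Hom\bigl((F,K),(0,\C_{v,a})\bigr)=\Hom(K_v/y_v,\O_a)$. So $(0,\C_{v,a})$ is the image under
$i_*$ of the skyscraper sheaf at $(v,a)$. It follows that the category $\cN$ of Lemma \ref{l:quot} is
the kernel of the projection from (\ref{eq:main}) to $\cF_R(W,\kappa)$.

This projection is a pullback of the Verdier localizations $\cK_v\to\cS_v$, and is itself a Verdier
localization. Indeed, it is essentially surjective, and morphisms in the quotient are filtered colimits
over modifications of the $K_v$, which commute with the fiber product. Lemma \ref{l:quot} now gives
$\Hol_R(U_q)\cong\cF_R(W,\kappa)$.
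\endproof

\proof[Proof of Theorem \ref{th:2}]
Let $X$ be a Del Pezzo surface with a smooth anticanonical curve $E$, and let $(G_i)$ be a full
exceptional collection on $X$. By Serre duality, $\Hom_X(G_i,G_j)=\Hom_E(G_i|_E,G_j|_E)$ for $i<j$. Also
each $G_i|_E$ is spherical, hence a shifted stable sheaf. So $\bD^b(X)=\Dir(G_i|_E)$, and $\Cl(G_i|_E)$
consists of the complexes whose support misses $E$. Since $E$ is ample, these are the complexes on
$X\setminus E$ with finite length cohomology.

The collection can be chosen so that, after shifts, the phases of the $G_i|_E$ are non-increasing and lie
in an interval of length less than $2$. This is immediate for a three-block collection. For every Del Pezzo
surface it holds for the dual of a well-cut very strong collection \cite[\S\S1.3, 2, 7]{BBG}.

Choose a rational direction in the remaining gap of phases, such that the opposite direction is not the
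class of any $G_i|_E$. An autoequivalence of $\bD^b(E)$ moves it to the direction of torsion sheaves. The
sequence $(G_i|_E)$ then has the form $(F_{v_i}(\epsilon_{v_i}a_i))$, in the order of \S\ref{ss:map}. These
data define a Looijenga pair, and Theorem \ref{th:1} gives $\bD_c(U_q)\cong\Cl(G_i|_E)$.

The last step uses only the numerical classes of the sheaves. For any $\kappa$, the vanishing cycles of $W_k$
are stable sheaves on $\C/(\Z+\Z\tau)$. By \cite[Lemma 3.1]{AKO}, up to an autoequivalence their classes are
those of the restrictions of
\begin{equation}\label{eq:std}
(\O,\ T_{\PP^2}(-1),\ \O(1),\ \O_{l_1},\dots,\O_{l_k}).
\end{equation}
By \cite{KO}, this collection can be mutated into $(G_i)$, up to shifts. The same mutations turn the vanishing
cycles into stable sheaves with the classes of the $G_i|_E$, and the preceding argument applies.
\endproof

For Theorem \ref{th:3} we give a description of zigzags in which the three periods play the same role. Fix the
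following data.

(i) A lattice $\Lambda\cong\Z^3$ and a homomorphism $\ell:\Lambda\to\C$ which extends to a surjection from
$V=\Lambda\otimes\R$. We give $V$ the sheaf of rings $\O=\ell^{-1}\O_\C^{an}$. The group
$\Gamma=\Lambda\rtimes\{\pm1\}$ acts on $(V,\O)$.

(ii) An alternating bicharacter $b:\Lambda\times\Lambda\to\C^*$. It defines a central extension
$\widetilde\Gamma$ of $\Gamma$ by $\C^*$, with generators $t_\lambda,s$ and relations
$$t_\lambda t_\mu=b(\lambda,\mu)\,t_{\lambda+\mu},\qquad s^2=1,\qquad st_\lambda s=t_{-\lambda}.$$
The elements $s_\lambda=t_\lambda s$ are involutions, and conjugation permutes them.

(iii) A union $\Sigma\subset V$ of $m$ free $\Gamma$-orbits. For each $\xi\in\Sigma$ we choose, equivariantly, an
open half-line $r_\xi$ which starts at $\xi$ and is parallel to $\ker\ell$.

Consider the $\widetilde\Gamma$-equivariant complexes $G$ of $\O$-modules, of weight one for $\C^*$, with three
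properties:
\begin{itemize}
\item away from $\Sigma$, $G$ is locally the pullback of a perfect complex on $\C$;
\item near $\xi\in\Sigma$ there is a triangle $\ell^{-1}P\to G\to(\ell^{-1}T_\xi)_{r_\xi}$, where $P$ is perfect,
$T_\xi$ is perfect and supported at $\ell(\xi)$, and the last term is an extension by zero;
\item $s_\lambda$ acts trivially on the derived fiber of $G$ at its fixed point $\lambda/2$.
\end{itemize}
The complex $T_\xi$ is functorial in $G$, since it is the cone of the generization map from $\xi$ to $r_\xi$. Let
$\cM$ be the category of such $G$ together with an isomorphism $T_\xi\cong V_\xi\otimes\O_{\ell(\xi)}$,
$V_\xi\in\bD^b(\C)$, for one $\xi$ in each orbit.

\begin{prop}\label{p:slice}
Let $e_1,e_2,e_3$ be a basis of $\Lambda$ such that $\ell(e_1),\ell(e_2)$ are independent over $\R$, and let
$t:V\to\R$ be the third coordinate. Suppose that the orbits in $\Sigma$ have representatives $\xi_i$ with
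$0<t(\xi_1)<\dots<t(\xi_m)<\frac12$. Then $\cM$ is equivalent to a category of zigzags with periods
$(\ell(e_1),\ell(e_2),\ell(e_3))$, with points $p_i=\ell(\xi_i)$, and with arrows directed as the $r_{\xi_i}$. The
line bundle $N$ has degree zero. As $b$ varies, every line bundle of degree zero occurs.
\end{prop}

\proof
For $h\in\Hom(\Lambda,\C)$, consider the operators
$$f(z)\mapsto e^{h(\lambda)(z-\ell(\lambda)/2)}f(z-\ell(\lambda)),\qquad f(z)\mapsto f(-z).$$
They make $\O$ equivariant for the bicharacter
$b_h(\lambda,\mu)=\exp\frac12\bigl(h(\lambda)\ell(\mu)-h(\mu)\ell(\lambda)\bigr)$, and each $s_\lambda$ acts trivially
at its fixed point. Tensoring with this line bundle identifies the categories for $b$ and $bb_h$. So we may assume
that $b$ is trivial on $\Lambda_0=\Z e_1+\Z e_2$.

The $t_\lambda$ with $\lambda\in\Lambda_0$ then form a subgroup, and $G$ descends to $V/\Lambda_0=E\times\R$. The
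quotient $\Gamma/\Lambda_0$ acts on the $t$-line with fundamental domain $[0,\frac12]$. All our conditions are local,
so $\cM$ can be computed by gluing over this interval. There are three kinds of local pieces.

Over an open interval containing no $t(\xi_i)$, the cohomology of $G$ is locally constant along the $t$-lines. So $G$
is pulled back from $E$ \cite[\S2.7]{KSch}, and by GAGA the local category is $\bD^b(E)$.

Over a small interval around $t(\xi_i)$, the complex is constant along the $t$-lines on a closed half-interval and on
the complementary open one. It is therefore the same as a morphism in $\bD^b(E)$, in the direction of $r_{\xi_i}$,
whose cone is $T_{\xi_i}$.

Near $t=0$ we get complexes on $E$ which are equivariant for $z\mapsto-z$, with trivial action on the fibers at the
four fixed points. These are exactly the pullbacks by $\pi_1$. Near $t=\frac12$ we descend instead by the lifts
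$t'_\lambda=b(\lambda,e_3)^{-1}t_\lambda$. They satisfy
$$s_{e_3}t'_\lambda s_{e_3}=t'_{-\lambda},\qquad t'_\lambda s_{e_3}=s_{\lambda+e_3}.$$
So the descended complex is a pullback by $\pi_2$, where $\sigma=\ell(e_3)$. The two descents differ by the flat line
bundle $N$ with holonomy $b(\,\cdot\,,e_3)^{\pm1}$.

Gluing these pieces gives the zigzags (\ref{eq:chain}). The character $b(\,\cdot\,,e_3)$ of $\Lambda_0$ is arbitrary,
which proves the last claim.
\endproof

\proof[Proof of Theorem \ref{th:3}]
By \S\ref{ss:ruled}, $\bD_c(X\setminus E)$ is a category of zigzags with $\deg N=0$. Put $\ell(e_j)=\omega_j$. By
Proposition \ref{p:slice} this category is $\cM$ for a suitable $b$, with any choice of increasing heights
$t(\xi_i)\in(0,\frac12)$.

The triple $(\omega_j')$ is the image of a second basis of $\Lambda$. Let $t'$ be its third coordinate. Since
$\omega_1',\omega_2'$ are independent over $\R$, the function $t'$ is not constant along $\ker\ell$. So for generic
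heights, no $t'(\xi_i)$ lies in $\frac12\Z$, and no $t'(\xi_i)\pm t'(\xi_j)$ with $i\ne j$ lies in $\Z$. Proposition
\ref{p:slice} then applies to the second basis as well. It presents $\cM$ as a category of zigzags with periods
$(\omega'_j)$, which is $\bD_c(X'\setminus E')$ by \S\ref{ss:ruled}.

For the last assertion, recall that the blowup of $\PP^2$ at two points is the blowup of a quadric at one point. Let
$f,g$ be the rulings of the quadric. By \cite{KO}, the first five terms of (\ref{eq:std}) can be mutated into
$(\O,\O(f),\O(g-f),\O(g),\O_l)$. The same mutations turn the vanishing cycles of $W_k$ into four line bundles of degrees
$0,2,0,2$, followed by $k-1$ skyscraper sheaves. A pair of line bundles of degrees $0,2$ has directed sum $\bD^b(\PP^1)$,
and its total functor is a twisted pullback along a double cover. Hence $\cF_c(W_k,\kappa)\cong\bD_c(X\setminus E)$ with
$m=k-1$.

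Conversely, every $\bD_c(X'\setminus E')$ with $m=k-1$ arises in this way. Indeed, by \S\ref{ss:ruled} and the inverse
mutations it is the category of closed objects for a sequence of stable sheaves with the classes of (\ref{eq:std}). Up to
autoequivalences, every such sequence occurs for some $\kappa'$. This is because, as in Lemma \ref{l:pos}, the positions of
the vanishing cycles are the periods of a lift of $\kappa'$ to a relative class, and every class with positive fiber area
contains a compatible form \cite[\S5]{AKO}.
\endproof

\begin{thebibliography}{KSch}

\bibitem[Au]{Au} D. Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor},
J. G\"okova Geom. Topol. 1 (2007).

\bibitem[AKO]{AKO} D. Auroux, L. Katzarkov, D. Orlov, \emph{Mirror symmetry for Del Pezzo surfaces: vanishing cycles and
coherent sheaves}, Invent. Math. 166 (2006).

\bibitem[BBG]{BBG} P. Bousseau, T. Bridgeland, L. Giovenzana, \emph{Boomerangs, elliptic curves and del Pezzo surfaces},
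arXiv:2612.33046.

\bibitem[CH]{CH} B. Charbonneau, J. Hurtubise, \emph{Singular Hermitian--Einstein monopoles on the product of a circle and
a Riemann surface}, Int. Math. Res. Not. (2011).

\bibitem[GHK]{GHK} M. Gross, P. Hacking, S. Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I},
Publ. Math. IH\'ES 122 (2015).

\bibitem[JR]{JR} N. Joshi, P. Roffelsen, \emph{On the monodromy manifold of $q$-Painlev\'e VI and its Riemann--Hilbert
problem}, Comm. Math. Phys. 404 (2023).

\bibitem[KaS]{KaS} M. Kapranov, V. Schechtman, \emph{Perverse schobers}, arXiv:1411.2772.

\bibitem[KSch]{KSch} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and
infinite dimensions}, arXiv:2402.07343.

\bibitem[Kr]{Kr} I. Krichever, \emph{Analytic theory of difference equations with rational and elliptic coefficients and
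the Riemann--Hilbert problem}, Russian Math. Surveys 59 (2004).

\bibitem[KO]{KO} S. Kuleshov, D. Orlov, \emph{Exceptional sheaves on Del Pezzo surfaces},
Russian Acad. Sci. Izv. Math. 44 (1995).

\bibitem[Mo1]{Mo1} T. Mochizuki, \emph{Doubly periodic monopoles and $q$-difference modules}, arXiv:1902.03551.

\bibitem[Mo2]{Mo2} T. Mochizuki, \emph{Triply periodic monopoles and difference modules on elliptic curves},
SIGMA 16 (2020).

\bibitem[Po]{Po} A. Polishchuk, \emph{$A_\infty$-structures on an elliptic curve}, Comm. Math. Phys. 247 (2004).

\bibitem[PZ]{PZ} A. Polishchuk, E. Zaslow, \emph{Categorical mirror symmetry: the elliptic curve},
Adv. Theor. Math. Phys. 2 (1998).

\bibitem[PR]{PR} M. van der Put, M. Reversat, \emph{Galois theory of $q$-difference equations},
Ann. Fac. Sci. Toulouse Math. 16 (2007).

\bibitem[Ra]{Ra} E. Rains, \emph{The noncommutative geometry of elliptic difference equations}, arXiv:1607.08876.

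\bibitem[RSZ]{RSZ} J.-P. Ramis, J. Sauloy, C. Zhang, \emph{Local analytic classification of $q$-difference equations},
Ast\'erisque 355 (2013).

\bibitem[Sa]{Sa} J. Sauloy, \emph{La filtration canonique par les pentes d'un module aux $q$-diff\'erences et le gradu\'e
associ\'e}, Ann. Inst. Fourier 54 (2004).

\bibitem[Se]{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Blowing up of non-commutative smooth surfaces},
Mem. Amer. Math. Soc. 154 (2001).

\end{thebibliography}

\end{document}
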